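\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[hmargin=2.7cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fs}{\mathscr{F}}

\begin{document}

\title{On the frame sets of Hermite functions of order two and higher and the Lam\'e equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The frame set conjecture is known to fail for every Hermite function $h_n$ with $n\ge2$, but the known counterexamples lie on four hyperbolas, and none of these frame sets has been determined. We show that the frame property is decided by one linear differential equation of order $n$ on a torus, which for $n=2$ is the Lam\'e equation. This gives the complete frame sets of $h_2$ and $h_3$ in terms of explicit tridiagonal determinants of theta constants. For every $n\ge2$ we prove that the counterexamples to the conjecture form an infinite discrete set: infinitely many hyperbolas contain one, and each hyperbola contains only finitely many.
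\end{abstract}

\section{Introduction}

Let $g\in L^2(\R)$ and $\alpha,\beta>0$. The Gabor system
$\cG(g,\alpha,\beta)=\{e^{2\pi i\beta m\,\cdot}g(\cdot-\alpha k)\}_{k,m\in\Z}$
is a frame for $L^2(\R)$ when
\[
\sum_{k,m\in\Z}\bigl|\langle f,e^{2\pi i\beta m\,\cdot}g(\cdot-\alpha k)\rangle\bigr|^2\asymp\|f\|^2\qquad\text{uniformly in }f\in L^2(\R).
\]
The pairs $(\alpha,\beta)$ with this property make up the \emph{frame set} $\fs(g)$. Our windows are the Hermite functions
\[
h_n(x)=H_n(\sqrt{2\pi}\,x)\,e^{-\pi x^2},
\]
where $H_n$ is the $n$th Hermite polynomial; the normalization plays no role. The density theorem and the Balian--Low theorem confine $\fs(h_n)$ to the region $\alpha\beta<1$. For odd $n$, Lyubarskii and Nes \cite{LN} showed that the hyperbolas $\alpha\beta=p/(p+1)$, $p\ge1$, lie outside $\fs(h_n)$ as well. The frame set conjecture \cite{Gro} predicted that there are no further obstructions. We call any further point outside $\fs(h_n)$ a \emph{counterexample}.

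The conjecture holds for $n=0$ \cite{Lyu,SW} and for $n=1$ \cite{FP}. Lemvig \cite{Lem17} and Horst, Lemvig and Videb\ae k \cite{HLV} disproved it for all $n\ge2$, with counterexamples on $\alpha\beta=\frac12,\frac13,\frac23$ for even $n$ and on $\alpha\beta=\frac13,\frac14$ for odd $n$. Recently Lemvig \cite{Lem26} proved that counterexamples can only occur when $\alpha\beta=p/q$ in lowest terms with $q-p\le n$. The purpose of this paper is to find out what happens on these hyperbolas. Throughout we assume $\alpha\beta<1$ and use the coordinates
\begin{equation}\label{eq:coord}
\kappa=\frac{\alpha\beta}{1-\alpha\beta},\qquad t=\frac\alpha\beta .
\end{equation}
If $\alpha\beta=p/q$ in lowest terms, we put $d=q-p$, so that $\kappa=p/d$ in lowest terms.

We determine $\fs(h_2)$ and $\fs(h_3)$ completely (Theorems~\ref{thm:h2} and~\ref{thm:h3}). To state the first result, let $\vartheta_2(t)=\sum e^{-\pi t(j+1/2)^2}$, $\vartheta_3(t)=\sum e^{-\pi tj^2}$ and $\vartheta_4(t)=\sum(-1)^je^{-\pi tj^2}$, with sums over $j\in\Z$, and put
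\begin{equation}\label{eq:v}
v_i=v_i(t)=-\frac\pi t-4\pi\,\frac{\vartheta_{i+1}'(t)}{\vartheta_{i+1}(t)},\qquad i=1,2,3.
\end{equation}
Then
\[
(\alpha,\beta)\notin\fs(h_2)\quad\Longleftrightarrow\quad 2\kappa\in\Z\ \text{ and }\ \det\bigl(v_1J_1^2+v_2J_2^2+v_3J_3^2\bigr)=0,
\]
where $J_1,J_2,J_3$ are the angular momentum matrices of spin $\kappa$, which have size $2\kappa+1$. It follows that $h_2$ has at least $2p-1$ counterexamples on $\alpha\beta=p/(p+1)$, and that its counterexamples accumulate at every point of the critical hyperbola $\alpha\beta=1$.

For every order $n\ge2$ we prove two complementary statements. There are counterexamples on \emph{every} hyperbola with $q-p\in\{1,2\}$ if $n$ is even, and on \emph{every} hyperbola with $q-p\in\{2,3\}$ if $n$ is odd (Theorem~\ref{thm:exist}); the hyperbolas of \cite{Lem17,HLV} are the first members of these families. On the other hand, no hyperbola contains infinitely many counterexamples (Theorem~\ref{thm:finite}). So the conjecture fails at infinitely many points, but it is correct outside a discrete subset of the region $\alpha\beta<1$.

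The main tool is a criterion valid for all $n$ (Theorem~\ref{thm:crit}): the frame property fails exactly when a certain linear differential equation of order $n$ has an entire solution of Gaussian growth. Its order does not depend on $p$ and $q$, in contrast to the size of the Zibulski--Zeevi matrix. For $n\ge4$ we do not turn this criterion into a closed formula, and we do not decide whether the remaining hyperbolas contain any counterexamples.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} contains an estimate for Hermite polynomials and the facts about theta functions that we need. In Section~\ref{sec:ode} we derive the differential equation and study the symmetries of its solutions. In Section~\ref{sec:h23} we solve it for $n=2$ and $n=3$. Section~\ref{sec:counter} is devoted to the existence and the number of counterexamples.

\subsection{Related works}

Gr\"ochenig and Lyubarskii \cite{GL} proved that $\alpha\beta<1/(n+1)$ is sufficient for the frame property, and Faulhuber, Shafkulovska and Zlotnikov \cite{FSZ} enlarged this region for large $n$. The first Hermite function was settled at rational densities by Liehr, Shafkulovska and Taylor \cite{LST}, and on all rectangular lattices by Faulhuber and Petersen \cite{FP}. Lemvig \cite{Lem26} extended the Wronskian method of \cite{FP} to all polynomial multiples of a Gaussian. For that class of windows, Ulanovskii and Zlotnikov \cite{UZ} showed that the bound of \cite{GL} is sharp. Like \cite{FP,Lem26}, we start from the characterization of frames by Gr\"ochenig, Romero and St\"ockler \cite{GRS}. Our existence proof combines a parity argument in the spirit of \cite{LN} with the idea from \cite{HLV} of producing a sign change near the largest zero of $h_n$.

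The facts about the Lam\'e equation that we use are classical: Halphen's substitution \cite[Ch.~XXIII]{WW}, Ince's description of the spectrum \cite{Ince}, and the relation to the quantum Euler top, which goes back to Kramers and Ittmann, see \cite{GV}. The absence of unitary monodromy for integer index on rectangular tori, which is behind one step in the proof of Theorem~\ref{thm:h2}, is also known, see \cite{CL}. To our knowledge, the connection with Gabor frames is new.

\section{Hermite functions and theta functions}\label{sec:prelim}

Since $\hat h_n=(-i)^nh_n$, the set $\fs(h_n)$ is invariant under $(\alpha,\beta)\mapsto(\beta,\alpha)$, that is, under $t\mapsto1/t$. We write $Q(x)=H_n(\sqrt{2\pi}\,x)$ and $K=\kappa(\kappa+1)$.

\subsection{The Hermite polynomials near their last extremum}

\begin{lemma}\label{lem:hermite}
Let $n\ge3$, and let $\eta$ be the largest zero of $H_{n-1}$. Then $\eta^2\ge n-\frac52$, $H_n(\eta)<0$, and $H_n>0$ on $[2\eta,\infty)$. If $x=\eta$ or $x\ge2\eta$, then
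\[
|H_n(y)|\le2^{n-1}\max\{1,|y|/x\}^n\,|H_n(x)|\qquad\text{for all }y\in\R.
\]
\end{lemma}

\begin{proof}
By Newton's identities, the squares of the zeros of $H_N$ sum to $N(N-1)/2$ and their fourth powers sum to $N(N-1)(2N-3)/4$. For $N=n-1$ the quotient of these sums is $n-\frac52$, and it is at most $\eta^2$.

Write $H=H_n$, so that $H'=2nH_{n-1}$ and $H''=2xH'-2nH$. The zeros of successive derivatives interlace. Hence $H(\eta)<0$, $H$ increases on $[\eta,\infty)$, and $H^{(k)}(\eta)\ge0$ for $k\ge1$. The function $H^2+H'^2/(2n)$ has derivative $2xH'^2/n$, so $|H|\le|H(\eta)|$ on $[-\eta,\eta]$. Moreover, $H''(\eta)=2n|H(\eta)|$ and $H'''(\eta)=4n\eta|H(\eta)|$. Taylor's formula and $\eta^2\ge\frac12$ give
\[
H(2\eta)\ge\bigl(-1+n\eta^2+\tfrac23n\eta^4\bigr)|H(\eta)|\ge|H(\eta)|.
\]
Thus $|H|\le|H(x)|$ on $[-x,x]$ whenever $x=\eta$ or $x\ge2\eta$. The last claim follows from the extremal property of the Chebyshev polynomial $T_n$ and the bound $|T_n(s)|\le2^{n-1}|s|^n$ for $|s|\ge1$.
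\end{proof}

\subsection{Theta functions and weighted translations}

We refer to \cite[Ch.~XX--XXI]{WW} for the standard facts in this subsection. Let $\Omega=\Z+it\Z$, with half periods $\omega_1=\frac12$, $\omega_2=\frac{1+it}2$, $\omega_3=\frac{it}2$ and Weierstrass functions $\wp$ and $\sigma$. The numbers $e_i=\wp(\omega_i)$ satisfy $e_1>e_2>e_3$ and sum to zero. For $\lambda>0$ and complex $w$, define
\[
T^\lambda_wF(z)=e^{-\pi\lambda(\bar wz+|w|^2/2)/t}F(z+w).
\]
This operator translates the function $|F(z)|e^{-\pi\lambda|z|^2/(2t)}$ by $w$. Put
\[
\theta(z)=\sum_{j\in\Z}e^{-\pi tj^2+2\pi ijz},\qquad\Theta(z)=e^{\pi z^2/(2t)}\theta(z),\qquad S=c\,T^1_{\omega_2}\Theta,
\]
where $c$ is chosen so that $S'(0)=1$. Both $\Theta$ and $S$ are real on $\R$. The function $\Theta$ is even, and $S$ is odd with simple zeros exactly on $\Omega$. For $\omega=1$ and $\omega=it$ we have $T_\omega^1\Theta=\Theta$ and $T^1_\omega S=-S$. Hence
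\[
V:=-(\log S)''=\wp+G,\qquad S(z)=e^{-Gz^2/2}\sigma(z),
\]
for a constant $G$. As $V(z)=-\pi/t-(\log\theta)''(z+\omega_2)$, the values $V(\omega_i)$ are the numbers $v_i$ in \eqref{eq:v}. So
\begin{equation}\label{eq:ev}
G=\tfrac13(v_1+v_2+v_3),\qquad e_i=v_i-G .
\end{equation}
Jacobi's imaginary transformation gives
\begin{equation}\label{eq:modular}
\Theta_{1/t}(z)=\sqrt t\,\Theta_t(itz),\qquad v_i(1/t)=-t^2v_{4-i}(t),
\end{equation}
where the subscript on $\Theta$ indicates the parameter. In particular, $v_2=e_2=v_1+v_3=0$ at $t=1$. Finally, as $t\to\infty$,
\begin{equation}\label{eq:cusp}
v_1=\pi^2-\frac\pi t+O(e^{-\pi t}),\qquad v_2,\,v_3=-\frac\pi t+O(e^{-\pi t}).
\end{equation}

\section{A differential equation in Gabor analysis}\label{sec:ode}

\subsection{The kernel of the pre-Gramian}

We use the following consequence of \cite[Theorems~2.1 and~3.3]{GRS}, stated in this form in \cite[Section~2]{Lem26}. For a window $g$ in the Feichtinger algebra, $\cG(g,\alpha,\beta)$ is not a frame if and only if there are $x\in\R$ and $0\ne c\in\ell^\infty(\Z)$ with $\sum_kc_kg(x+\alpha l-k/\beta)=0$ for all $l\in\Z$.

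Write $x=(\alpha-1/\beta)\xi$ and shift both indices by $\xi$. Then $(\alpha,\beta)\notin\fs(h_n)$ if and only if, for some $\xi\in\R$, there is a bounded nonzero sequence $(c_\nu)_{\nu\in\xi+\Z}$ such that
\begin{equation}\label{eq:Phi}
\Phi(l):=\sum_{\nu\in\xi+\Z}c_\nu h_n(\alpha l-\nu/\beta)=0\qquad\text{for all }l\in\xi+\Z.
\end{equation}
With $j=l-\nu$ we have
\[
\alpha l-\frac\nu\beta=\alpha\Bigl(j-\frac\nu\kappa\Bigr)=\frac j\beta-\frac{\alpha l}\kappa,\qquad
\Bigl(\alpha l-\frac\nu\beta\Bigr)^2=tj^2+\frac{t\nu^2}\kappa-\frac{tl^2}{\kappa+1}.
\]
So, in terms of $a_\nu=c_\nu e^{-\pi t\nu^2/\kappa}$, condition \eqref{eq:Phi} reads
\begin{equation}\label{eq:rec}
\sum_{j\in\Z}Q\Bigl(\frac j\beta-\frac{\alpha l}\kappa\Bigr)e^{-\pi tj^2}a_{l-j}=0\qquad\text{for all }l\in\xi+\Z.
\end{equation}
The left-hand side is the coefficient of $e^{2\pi ilz}$ in $Lu$, where
\begin{equation}\label{eq:L}
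u(z)=\sum_{\nu\in\xi+\Z}a_\nu e^{2\pi i\nu z},\qquad
L=\sum_{j\in\Z}e^{-\pi tj^2+2\pi ijz}\,Q\bigl(\alpha(j-D/\kappa)\bigr),\qquad D=\frac1{2\pi i}\frac d{dz}.
\end{equation}
Here $L$ is a differential operator of order $n$ whose leading coefficient is a constant multiple of $\theta$.

\subsection{The frame criterion}

The operator $L$ takes a simple form in terms of the bilinear derivative of Hirota type
\[
[U,F](z)=\frac{d^n}{ds^n}\Big|_{s=0}U(z+s)F(z-\kappa s)=\sum_{r=0}^n\binom nr(-\kappa)^rF^{(r)}(z)\,U^{(n-r)}(z).
\]
The dependence on $s$ cancels in the exponential factors, so
\begin{equation}\label{eq:cov}
[T^\kappa_wU,T^1_wF]=T^{\kappa+1}_w[U,F].
\end{equation}

\begin{lemma}\label{lem:bracket}
If $U(z)=e^{\pi\kappa z^2/(2t)}u(z)$, then $[U,\Theta]=\gamma^ne^{\pi(\kappa+1)z^2/(2t)}Lu$ with $\gamma=-i\kappa\sqrt{\pi/2}\,/\alpha$.
\end{lemma}

\begin{proof}
Both sides are differential operators in $u$, so it suffices to take $u=e^{2\pi i\nu z}$. Since $\gamma^2=-\pi K/(2t)$, we have
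\[
U(z+s)\Theta(z-\kappa s)=e^{\pi(\kappa+1)z^2/(2t)}\sum_{j\in\Z}e^{-\pi tj^2+2\pi i(j+\nu)z}\,e^{2x_j\gamma s-\gamma^2s^2},
\]
where $x_j=\sqrt{2\pi}\,\alpha(j-\nu/\kappa)$. Now use $e^{2xr-r^2}=\sum_kH_k(x)r^k/k!$.
\end{proof}

Let $F$ be either $\Theta$ or $S$. We denote by $W$ the space of entire solutions of $[U,F]=0$, so $\dim W\le n$, and by $W_b$ the subspace on which
\begin{equation}\label{eq:growth}
\sup_z|U(z)|\,e^{-\pi\kappa|z|^2/(2t)}<\infty.
\end{equation}
By \eqref{eq:cov}, the operator $T_{\omega_2}^\kappa$ carries these two spaces for $F=\Theta$ onto those for $F=S$. For either choice, both spaces are invariant under
\[
A=T_1^\kappa,\qquad B=T_{it}^\kappa,\qquad RU(z)=U(-z),\qquad U^*(z)=\overline{U(\bar z)}.
\]
The operators $A$ and $B$ are isometries for the norm \eqref{eq:growth}, and direct computation gives
\begin{equation}\label{eq:rel}
\begin{gathered}
AB=e^{2\pi i\kappa}BA,\qquad RAR=A^{-1},\qquad RBR=B^{-1},\\
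AU^*=(AU)^*,\qquad BU^*=(B^{-1}U)^*.
\end{gathered}
\end{equation}
Under the substitution of Lemma~\ref{lem:bracket}, $A$ becomes $u\mapsto u(\cdot+1)$, while $B$ sends $e^{-\pi t\nu^2/\kappa+2\pi i\nu z}$ to the same function with $\nu+\kappa$ in place of $\nu$.

\begin{theorem}\label{thm:crit}
Let $n\ge1$ and $\alpha\beta<1$. Then $\cG(h_n,\alpha,\beta)$ fails to be a frame if and only if $W_b\ne\{0\}$, that is, if and only if
\[
\sum_{r=0}^n\binom nr(-\kappa)^rS^{(r)}U^{(n-r)}=0
\]
has a nonzero entire solution $U$ satisfying \eqref{eq:growth}.
\end{theorem}

\begin{proof}
We may take $F=\Theta$. For $U=e^{\pi\kappa z^2/(2t)}u$, condition \eqref{eq:growth} means $|u(x+iy)|\le Ce^{\pi\kappa y^2/t}$.

If $c\neq0$ is bounded and satisfies \eqref{eq:Phi}, then the function $u$ in \eqref{eq:L} is entire and nonzero, $Lu=0$, and
\[
|u(x+iy)|\le\|c\|_\infty\,e^{\pi\kappa y^2/t}\sum_{\nu\in\xi+\Z} e^{-\pi t(\nu+\kappa y/t)^2/\kappa}\le Ce^{\pi\kappa y^2/t}.
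\]

Conversely, if $W_b\ne\{0\}$, the isometry $A$ has an eigenvector $U\in W_b$ with eigenvalue $e^{2\pi i\xi}$, $\xi\in\R$. Then $u$ has an expansion as in \eqref{eq:L}, and $Lu=0$ gives \eqref{eq:rec}. Computing $a_\nu$ on the line $\operatorname{Im}z=y$ yields $|a_\nu|\le Ce^{\pi\kappa y^2/t+2\pi\nu y}$. The choice $y=-t\nu/\kappa$ shows that $c$ is bounded.
\end{proof}

\subsection{Symmetries of the space of solutions}

\begin{lemma}\label{lem:W}
Suppose that $W\ne\{0\}$.
\begin{enumerate}
\item[(i)] The number $\kappa$ is rational, and its denominator $d$ divides the dimension of every subspace of $W$ that is invariant under $A$ and $B$. In particular, $d\le n$.
\item[(ii)] If $2d>n$, then $\dim W=d$, the pair $A,B$ acts irreducibly on $W$, $A^d=\pm I$, $B^d=\pm I$, and $W_b=W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take determinants in $AB=e^{2\pi i\kappa}BA$. If $2d>n$, then (i) forces $\dim W=d$ and irreducibility. The operators $A^d$ and $B^d$ commute with $A$ and $B$, so they are scalars. They are conjugate to their inverses by $R$, so the scalars are $\pm1$. The function in \eqref{eq:growth} is therefore doubly periodic, and hence bounded, for every $U\in W$.
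\end{proof}

\begin{remark}
Part (i) recovers the result of \cite{Lem26} for Hermite windows. For $n=1$ the equation is $SU'=\kappa S'U$, and its solution $S^\kappa$ is entire exactly when $\kappa\in\Z$. This recovers the theorem of \cite{FP}.
\end{remark}

For $F=S$ the singular points of the equation are the points of $\Omega$. The equation begins with $SU^{(n)}-n\kappa S'U^{(n-1)}$, so they are regular singular points with exponents
\begin{equation}\label{eq:exp}
0,\ 1,\ \dots,\ n-2,\quad n-1+n\kappa .
\end{equation}
Away from $\Omega$ we can write $U=S^\kappa y$ locally. Taylor expansion of $\log S$ gives
\[
U(z+s)S(z-\kappa s)=S(z)^{\kappa+1}\,y(z+s)\exp\Bigl(-KV(z)\frac{s^2}2+K(\kappa-1)V'(z)\frac{s^3}6+O(s^4)\Bigr).
\]
Hence $[U,S]=0$ is equivalent to
\begin{align}
y''&=K(\wp+G)\,y&&\text{if }n=2,\label{eq:lame}\\
y'''&=3KVy'-K(\kappa-1)V'y&&\text{if }n=3.\label{eq:third}
\end{align}
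Equation \eqref{eq:lame} is the Lam\'e equation of index $\kappa$. For $\omega\in\Omega$, the operator $T^\kappa_\omega$ acts on $y$ as translation by $\omega$, up to a unimodular constant.

\section{The frame sets of the second and third Hermite functions}\label{sec:h23}

In this section $F=S$.

\subsection{The second Hermite function}

Put $a=v_1-v_2>0$ and $b=v_2-v_3>0$. For $2\kappa\in\Z$, let $M_\kappa(t)$ be the real symmetric tridiagonal matrix, indexed by $m=-\kappa,-\kappa+1,\dots,\kappa$, with entries
\begin{equation}\label{eq:M}
M_{m,m}=Kv_2+(a-b)m^2,\qquad M_{m,m+1}=\bigl(m+\tfrac12\bigr)\sqrt{ab(\kappa-m)(\kappa+m+1)}.
\end{equation}
In terms of the standard spin matrices, $M_\kappa=v_2(J_x^2+J_y^2+J_z^2)+(a-b)J_z^2+\sqrt{ab}\,(J_xJ_z+J_zJ_x)$. The quadratic form
\begin{equation}\label{eq:form}
v_2(x^2+y^2+z^2)+(a-b)z^2+2\sqrt{ab}\,xz
\end{equation}
has eigenvalues $v_1,v_2,v_3$. So $M_\kappa$ is unitarily equivalent to the matrix $\sum v_iJ_i^2$ of the introduction.

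We need Ince's theorem \cite{Ince}, see also \cite[Section~2]{Tak}. Let $\kappa$ be a positive integer, and consider $y''=(K\wp+E)y$ for a rectangular lattice. There are exactly $2\kappa+1$ values $E_0<\dots<E_{2\kappa}$ of $E$ for which some nonzero solution is periodic up to sign with respect to both periods. Moreover, some nonzero solution is bounded on the horizontal line through the imaginary half period if and only if
\begin{equation}\label{eq:ince}
E\in(-\infty,E_0]\cup[E_1,E_2]\cup\dots\cup[E_{2\kappa-1},E_{2\kappa}].
\end{equation}

\begin{theorem}\label{thm:h2}
Let $\alpha\beta<1$, and define $\kappa$ and $t$ by \eqref{eq:coord}. Then $\cG(h_2,\alpha,\beta)$ fails to be a frame if and only if $2\kappa\in\Z$ and $\det M_\kappa(t)=0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:W} we may assume $2\kappa\in\Z$. For a polynomial $f$ of degree at most $2\kappa$, put
\[
U_f(2w)=S(w)^{4\kappa}f(X),\qquad X=\wp(w)-e_2.
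\]
The function $U_f$ is entire and satisfies \eqref{eq:growth}. We first show that $W$ contains some $U_f\ne0$ if and only if $\det M_\kappa=0$.

We have $\wp'(w)^2=4\psi(X)$ with $\psi(X)=X(X-a)(X+b)$. The duplication formulas read $S(2w)=-\wp'(w)S(w)^4$ and $\wp(2w)=\psi'^2/(4\psi)-\psi''/3$. Thus $y=U_f/S^\kappa$ is a constant multiple of $\psi^{-\kappa/2}f$. For $z=2w$ we have $d^2/dz^2=\psi\,\partial_X^2+\frac12\psi'\partial_X$, so \eqref{eq:lame} becomes Halphen's equation
\[
\mathcal Hf:=KGf-\psi f''+\bigl(\kappa-\tfrac12\bigr)\psi'f'-\tfrac16\kappa(2\kappa-1)\psi''f=0.
\]
Using $G=v_2+(a-b)/3$, we find for $k=\kappa+m$ that
\[
\mathcal HX^k=(\kappa-m)\bigl(m+\tfrac12\bigr)X^{k+1}+\bigl(Kv_2+(a-b)m^2\bigr)X^k+ab(\kappa+m)\bigl(m-\tfrac12\bigr)X^{k-1}.
\]
So $\mathcal H$ preserves the polynomials of degree at most $2\kappa$. Its matrix is tridiagonal, with the same diagonal and the same products of opposite off-diagonal entries as $M_\kappa$. The two determinants therefore agree, as claimed. In particular, $\det M_\kappa=0$ implies $W_b\ne\{0\}$.

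Conversely, suppose that $W_b\ne\{0\}$. It is enough to find an even $U\in W\setminus\{0\}$ with $A^2U=B^2U=U$. Indeed, $U(2w)/S(w)^{4\kappa}$ is then an even elliptic function whose poles lie in $\Omega$ and have order at most $4\kappa$, so $U=U_f$ for some $f$.

If $d=2$, both exponents $0$ and $2\kappa+1$ in \eqref{eq:exp} are even, so $W$ contains no nonzero odd function. Hence $R=I$ on $W$, and \eqref{eq:rel} gives $A^2=B^2=I$.

If $d=1$, the commuting isometries $A$ and $B$ have a joint eigenvector $U\in W_b$. Then $y=U/S^\kappa$ is a meromorphic solution of \eqref{eq:lame} with $|y|$ periodic for $\Omega$. It is bounded on $\omega_3+\R$, so $E=KG$ satisfies \eqref{eq:ince}. It is also bounded on $\omega_1+i\R$. The function $y(iz)$ solves the Lam\'e equation for the lattice $i\Omega$ with parameter $-E$, and the special values for that lattice are the numbers $-E_j$. Ince's theorem for $i\Omega$ thus gives
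\[
E\in[E_0,E_1]\cup[E_2,E_3]\cup\dots\cup[E_{2\kappa},\infty).
\]
Therefore $E=E_j$ for some $j$, and \eqref{eq:lame} has a solution $y_1\ne0$ that is periodic up to sign. The function $U_1=S^\kappa y_1$ lies in $W$ and is fixed by $A^2$ and $B^2$. If $U_1(0)=0$, then by \eqref{eq:exp} the function $y_1$ would be entire, bounded and zero at the origin, which is impossible. So $U_1+RU_1$ is nonzero and has the required properties.
\end{proof}

For example, the condition is $v_1+v_2+v_3=0$ on $\alpha\beta=\frac13$, and $(v_1+v_2)(v_2+v_3)(v_1+v_3)=0$ on $\alpha\beta=\frac12$.

\subsection{The third Hermite function}

For $i=1,2,3$, let $\Delta_i=\prod_{j\ne i}(v_i-v_j)$, and let $e_i$ be as in \eqref{eq:ev}. Define the tridiagonal determinants $P_k=P_k^{(i)}$ by $P_{-1}=0$, $P_0=1$ and
\begin{equation}\label{eq:P}
\begin{split}
P_{k+1}={}&3\bigl(4(\kappa-k)^2e_i-Kv_i\bigr)P_k\\
&+2k(2\kappa-2k+1)(3\kappa-2k+1)(3\kappa-2k+2)\,\Delta_i\,P_{k-1}.
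\end{split}
\end{equation}

\begin{theorem}\label{thm:h3}
Let $\alpha\beta<1$. Then $\cG(h_3,\alpha,\beta)$ fails to be a frame if and only if $\alpha\beta=p/q$ in lowest terms and one of the following holds:
\begin{enumerate}
\item[(i)] $q-p=1$;
\item[(ii)] $q-p\in\{2,3\}$ and $P^{(i)}_{\lfloor p/2\rfloor+1}=0$ for some $i\in\{1,2,3\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:W} and \cite{LN}, only $d=2$ and $d=3$ need to be considered, and in these cases the frame property fails if and only if $W\ne\{0\}$. Put $N=\lfloor p/2\rfloor$.

The Wronskian $w=y_1y_2'-y_1'y_2$ of two local solutions of \eqref{eq:third} solves the adjoint equation
\begin{equation}\label{eq:adj}
w'''-3KVw'-K(\kappa+2)V'w=0,
\end{equation}
whose exponents at $0$ are $-2\kappa$, $\kappa+1$ and $\kappa+2$. Every element of the second exterior power of a three-dimensional space is decomposable. So the Wronskian identifies the second exterior power of the solution space of \eqref{eq:third} with the solution space of \eqref{eq:adj}. In particular, a plane of solutions of \eqref{eq:third} is determined by its Wronskian. Both equations are invariant under $z\mapsto-z$, so their Frobenius recursions at $0$ proceed in steps of two.

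Fix $i$ and let $X=\wp(z)-e_i$, so that $\wp'^2=4(X^3+3e_iX^2+\Delta_iX)$ and $V=X+v_i$. For $w=X^r$, the left-hand side of \eqref{eq:adj} equals $\wp'$ times
\[
(r-\kappa)(2r+\kappa+1)(2r+\kappa+2)X^r+3r(4r^2e_i-Kv_i)X^{r-1}+2r(r-1)(2r-1)\Delta_iX^{r-2}.
\]
Hence $w=\sum_{k\ge0}w_kX^{\kappa-k}$, with $w_0=1$ and $w_{-1}=0$, solves \eqref{eq:adj} if and only if, for all $k\ge0$ and with $r=\kappa-k$,
\begin{equation}\label{eq:wk}
\lambda_kw_{k+1}=3(4r^2e_i-Kv_i)w_k+2(r+1)(2r+1)\Delta_iw_{k-1},
\end{equation}
where $\lambda_k=(k+1)(3\kappa-2k-1)(3\kappa-2k)/(\kappa-k)$. We have $\lambda_k=0$ only when $d=3$ and $k=N$. Comparison with \eqref{eq:P} shows that $P_k=\lambda_0\cdots\lambda_{k-1}w_k$ for $k\le N$. It also shows that the right-hand side of \eqref{eq:wk} for $k=N$ is a nonzero multiple of $P_{N+1}$.

\emph{The case $d=3$.} Here $W\ne\{0\}$ means that all solutions of $[U,S]=0$ are entire. The exponents \eqref{eq:exp} are $0,1,p+2$, and the equation is invariant under $A$ and $B$. So this happens if and only if the local monodromy at $0$ is scalar. That property is equivalent to the same property for \eqref{eq:third}, and hence for \eqref{eq:adj}. The exponents of \eqref{eq:adj} are congruent modulo $\Z$, and $\kappa+1$ and $\kappa+2$ always give solutions without logarithms. So the monodromy is scalar if and only if there is a solution $z^{-2\kappa}(1+O(z^2))$ whose second factor is an even power series. Such a solution exists if and only if \eqref{eq:wk} is solvable, that is, if and only if $P_{N+1}=0$.

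\emph{The case $d=2$.} Now $\kappa-N=\frac12$, and $P_{N+1}=0$ is equivalent to $w_{N+1}=0$. The last term of \eqref{eq:wk} vanishes for $k=N+1$, so in this case the series terminates. Hence $P_{N+1}^{(i)}=0$ if and only if \eqref{eq:adj} has a solution
\begin{equation}\label{eq:lametype}
w=\sqrt{\wp-e_i}\;f(\wp),\qquad f\text{ a polynomial of degree }N.
\end{equation}
The exponents \eqref{eq:exp} are $0$, $1$ and a non-integer. So the solutions of $[U,S]=0$ that are holomorphic at $0$ form a plane, spanned by an even function $U_1$ of order $0$ and an odd function $U_2$ of order $1$. The corresponding Wronskian is $w_*=S^{-p}(U_1U_2'-U_1'U_2)$. Up to a factor, it is the only solution of \eqref{eq:adj} that is meromorphic at $0$.

Suppose that \eqref{eq:lametype} is a solution. Then $w_*$ is a multiple of it, so $w_*$ is meromorphic everywhere and periodic up to sign. Near each $\omega\in\Omega$, the plane of solutions holomorphic at $\omega$ therefore has Wronskian proportional to $w_*$. So does every analytic continuation of the plane spanned by $U_1$ and $U_2$. These planes must coincide, and hence $U_1$ and $U_2$ are entire.

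Conversely, suppose that $W\ne\{0\}$. Then $W$ is spanned by $U_1$ and $U_2$, and $A^2=\epsilon_1I$, $B^2=\epsilon_2I$ with signs $\epsilon_1,\epsilon_2$. Since $AB=-BA$, both operators have trace zero, so $\det A=-\epsilon_1$ and $\det B=-\epsilon_2$. As $p$ is odd, it follows that
\[
w_*(z+1)=\epsilon_1w_*(z),\qquad w_*(z+it)=\epsilon_2w_*(z).
\]
If $\epsilon_1=\epsilon_2=1$, then $R$ commutes with $A$ and $B$ by \eqref{eq:rel}. It is then scalar by irreducibility, which is false. So $w_*$ has the same multipliers as one of the three odd functions $\sqrt{\wp-e_i}$. The quotient is an even elliptic function with a pole of order $p-1$ at $0$. It has at most a simple pole at $\omega_i$, and hence none, because it is even. Thus $w_*$ has the form \eqref{eq:lametype}.
\end{proof}

\section{Counterexamples}\label{sec:counter}

\subsection{Number and location for the second Hermite function}

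\begin{corollary}\label{cor:count}
\begin{enumerate}
\item[(i)] The window $h_2$ has at least $2p-1$ counterexamples on $\alpha\beta=p/(p+1)$, and, for odd $p$, at least $(p+1)/2$ on $\alpha\beta=p/(p+2)$.
\item[(ii)] For $\alpha<1$, the system $\cG(h_2,\alpha,\alpha)$ is a frame unless $\alpha^2=\frac k{k+1}$ or $\alpha^2=\frac{4k-3}{4k-1}$ for some integer $k\ge1$, and in these cases it is not.
\item[(iii)] Every point of the hyperbola $\alpha\beta=1$ is a limit of counterexamples for $h_2$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\kappa\in\Z$, no off-diagonal entry in \eqref{eq:M} vanishes, so $\dim\ker M_\kappa\le1$. Otherwise $M_\kappa$ splits into two such blocks of size $\kappa+\frac12$, and $\dim\ker M_\kappa\le2$.

(i) By \eqref{eq:cusp}, $M_\kappa(t)=\operatorname{diag}(\pi^2m^2-\pi K/t)+O(e^{-\pi t/2})$. For large $t$ this matrix is invertible, with one negative eigenvalue if $\kappa\in\Z$ and none otherwise. By \eqref{eq:modular}, $M_\kappa(1/t)$ is similar to $-t^2M_\kappa(t)$. So at least $2\kappa-1$, respectively $2\kappa+1$, eigenvalues change sign as $t$ runs through $(0,\infty)$. The bounds on the kernel give the claim.

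(ii) At $t=1$ the diagonal of $M_\kappa$ vanishes. The matrix is then singular if and only if its blocks have odd size.

(iii) Up to $o(1)$, the entries of $M_\kappa/\kappa^2$ are continuous functions of $m/\kappa$. Computing traces of powers as in \cite{KMS}, we see that its eigenvalue distribution converges, as $\kappa\to\infty$, to the distribution of
\[
v_2+(a-b)z^2+2\sqrt{ab}\,z\sqrt{1-z^2}\cos\varphi,\qquad(z,\varphi)\text{ uniform in }[-1,1]\times[0,2\pi].
\]
This is the distribution of the form \eqref{eq:form} on the unit sphere.

Let $t>1$. By \eqref{eq:v}, $v_1$ and $v_2$ have the signs of $\sum(4\pi tj^2-1)e^{-\pi tj^2}$, taken over $\Z+\frac12$ and over $\Z$, respectively. The first sum is positive. The second vanishes at $t=1$ and decreases for $t\ge1$. Hence $v_1>0>v_2>v_3$, and the proportion of negative eigenvalues of $M_\kappa(t)$ tends to
\[
\frac1{2\pi}\int_0^{2\pi}\Bigl(\frac{\rho(\varphi)}{v_1+\rho(\varphi)}\Bigr)^{1/2}d\varphi,\qquad\rho(\varphi)=-v_2\cos^2\varphi-v_3\sin^2\varphi.
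\]
This function of $t$ is positive and real-analytic on $(1,\infty)$, and it tends to $0$ at infinity. So it is constant on no interval. Consequently, any given interval in $(1,\infty)$ contains a zero of $\det M_\kappa$ once $\kappa$ is large. The symmetry $t\mapsto1/t$ completes the proof.
\end{proof}

\subsection{Non-frame property for Hermite functions of arbitrary order}

\begin{theorem}\label{thm:exist}
Let $n\ge2$, and let $p<q$ be coprime positive integers. Suppose that $n$ is even and $q-p\in\{1,2\}$, or that $n$ is odd and $q-p\in\{2,3\}$. Then the hyperbola $\alpha\beta=p/q$ contains a point outside $\fs(h_n)$.
\end{theorem}

\begin{proof}
We first remove some special cases. Corollary~\ref{cor:count} covers $n=2$, and the case $p=1$, $n\ge4$ is proved in \cite[Sections~5.1--5.2]{HLV}. For $n=3$ and $p\in\{1,2,4\}$ we use Theorem~\ref{thm:h3}. At $t=1$ we have $e_2=v_2=0$, so $P_k^{(2)}=0$ for odd $k$; this settles $p=1$ and $p=4$. For $p=2$, the function $P_2^{(2)}$ equals $\frac43\Delta_2<0$ at $t=1$, and by \eqref{eq:cusp} it has a positive limit as $t\to\infty$, so it has a zero. From now on $n\ge3$ and $p\ge2$, and if $n=d=3$, then $p\ge5$.

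\emph{Step 1: a square system.} Let $\Gamma=\xi+\Z$, where $\xi=\frac12,\ \frac p4,\ -\frac p3$ for $d=1,2,3$, respectively. Put
\[
\nu_+=\frac\kappa2,\qquad\nu_-=-\frac{(d-1)\kappa}2,\qquad l_+=\nu_++\frac12,\qquad l_-=\nu_--\frac{d-1}2.
\]
Then $\alpha l_\pm=\nu_\pm/\beta$. All four points lie in $\xi+\frac12\Z$, so the reflections in them preserve $\Gamma$. Since $\nu_-\notin\Gamma$ for $d=1$ and $\nu_-\in\Gamma$ for $d=3$, we have
\[
\Gamma_0:=\Gamma\cap[\nu_-,\nu_+]=\Gamma\cap(l_-,l_+).
\]
Let $\epsilon_\pm=(-1)^{n+1}$ if $l_\pm\in\Gamma$, and $\epsilon_\pm=1$ otherwise. If $\nu_\pm\in\Gamma$, then $\epsilon_\pm=1$. Indeed, $\nu_\pm$ and $l_\pm$ can both lie in $\Gamma$ only for the lower sign and $d=3$, and then $n$ is odd. Therefore every vector $(c_\nu)_{\nu\in\Gamma_0}$ extends uniquely to a bounded sequence on $\Gamma$ with $c_{2\nu_\pm-\nu}=\epsilon_\pm c_\nu$.

For such a sequence, the function $\Phi$ in \eqref{eq:Phi} satisfies $\Phi(2l_\pm-l)=(-1)^n\epsilon_\pm\Phi(l)$. In particular, $\Phi(l_\pm)=0$ if $l_\pm\in\Gamma$. Hence $\Phi$ vanishes on $\Gamma$ as soon as it vanishes on $\Gamma_0$.

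The equations \eqref{eq:rec} with $l\in\Gamma_0$ thus form a square system for $(a_\nu)_{\nu\in\Gamma_0}$. Its matrix $\mathcal N$ is real and depends continuously on $\alpha$ along the hyperbola. It suffices to show that $\det\mathcal N$ changes sign. Since $0\in[\nu_-,\nu_+]$, folding a point of $\Gamma$ into $\Gamma_0$ by reflections does not increase its modulus. So each $a_{l-j}$ is one of the unknowns times a factor of modulus at most $1$. Consequently,
\begin{equation}\label{eq:rows}
\mathcal N=\operatorname{diag}\bigl(Q(-\alpha l/\kappa)\bigr)+\mathcal E,\qquad
\sum_{\nu\in\Gamma_0}|\mathcal E_{l\nu}|\le\sum_{j\ne0}\Bigl|Q\Bigl(\frac j\beta-\frac{\alpha l}\kappa\Bigr)\Bigr|e^{-\pi tj^2}.
\end{equation}

\emph{Step 2: diagonal dominance.} The smallest modulus of a point of $\Gamma_0$ is $\xi_0=\frac12,\frac14,\frac13$ for $d=1,2,3$. It is attained once, and all other points have modulus at least $2\xi_0$. We parametrize the hyperbola by $x=\sqrt{2\pi}\,\alpha\xi_0/\kappa$ and put $x_l=x|l|/\xi_0\ge x$. Then $Q(-\alpha l/\kappa)=\pm H_n(x_l)$, with a sign independent of $x$. Moreover, $\sqrt{2\pi}/\beta=\mu x$, where
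\[
\mu=2q,\quad\pi t=2pqx^2\quad\text{if }d\le2;\qquad\quad\mu=q,\quad\pi t=\tfrac12pqx^2\quad\text{if }d=3.
\]
Let $x=\eta$ or $x=2\eta$, with $\eta$ as in Lemma~\ref{lem:hermite}. Each $x_l$ is then equal to $\eta$ or at least $2\eta$. By that lemma, the right-hand side of \eqref{eq:rows} is at most $|H_n(x_l)|$ times
\begin{equation}\label{eq:dom}
\sum_{j\ge1}2^n(1+\mu j)^ne^{-\pi tj^2}\le\rho^n\sum_{j\ge1}\bigl(j\,e^{-\pi t(j^2-1)/n}\bigr)^n,\qquad\rho=(2+2\mu)e^{-\pi t/n}.
\end{equation}
Since $x^2\ge n-\frac52$, we have the following bounds, each of which is largest for the smallest admissible $p$:
\[
\begin{array}{lll}
d=1,& n\ge4,\ p\ge2:&\rho\le(4q+2)e^{-3pq/4}\le14e^{-9/2}<0.2,\\
d=2,& n\ge3,\ p\ge3:&\rho\le(4q+2)e^{-pq/3}\le22e^{-5}<0.2,\\
d=3,& n\ge5,\ p\ge2:&\rho\le(2q+2)e^{-pq/4}\le12e^{-5/2}<0.986,\\
d=3,& n=3,\ p\ge5:&\rho\le(2q+2)e^{-pq/12}\le18e^{-10/3}<0.7.
\end{array}
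\]
In all cases $\rho^n<0.94$. As $\mu\ge5$, we also get $e^{-\pi t/n}<\frac1{12}$, so the last sum in \eqref{eq:dom} is less than $1.01$. Thus \eqref{eq:dom} is less than $1$.

It follows that $\mathcal N-s\mathcal E$ is strictly diagonally dominant for $0\le s\le1$. Hence $\det\mathcal N$ has the sign of $\pm\prod_{l\in\Gamma_0}H_n(x_l)$. Exactly one factor is negative for $x=\eta$, and none is negative for $x=2\eta$. So $\det\mathcal N$ vanishes for some $x\in(\eta,2\eta)$.
\end{proof}

The points found in Step~2 have $\alpha\asymp p\sqrt n$, which extends the growth rate $\sqrt n$ observed in \cite{HLV}.

\subsection{Finiteness on each hyperbola}

\begin{theorem}\label{thm:finite}
Let $n\ge2$, and let $p<q$ be coprime positive integers. Suppose that $n$ is even or $q-p\ge2$. Then all but finitely many points of the hyperbola $\alpha\beta=p/q$ belong to $\fs(h_n)$.
\end{theorem}

\begin{proof}
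We take $F=\Theta$. By symmetry it suffices to consider $t\ge1$. Constants may depend on $n$, $p$ and $q$.

Since $\theta>0$ on $\R$, the equation $Lu=0$ is a regular equation with $1$-periodic coefficients on $\R$. Let $\cA(t)$ be its $n\times n$ monodromy matrix, which is real-analytic in $t>0$. The space $W$ embeds into the solution space of this equation in such a way that $A$ acts as the monodromy.

Let $\nu_1,\dots,\nu_n$ be the zeros of $\nu\mapsto Q(-\alpha\nu/\kappa)$. They are distinct constant multiples of $t^{-1/2}$, and they are all nonzero if $n$ is even. By \eqref{eq:L}, after division by its leading coefficient, $L$ differs from $\prod_i(D-\nu_i)$ by an operator whose coefficients are $O(e^{-\pi t})$ on $\R$. So the characteristic polynomial of $\cA(t)$ differs from $\prod_i(\lambda-e^{2\pi i\nu_i})$ by $O(e^{-\pi t})$ in each coefficient. The eigenvalues of $\cA(t)$ are therefore
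\begin{equation}\label{eq:floquet}
e^{2\pi i\nu_i}+O(e^{-\pi t/n}),\qquad i=1,\dots,n.
\end{equation}
For large $t$ they are simple and close to $1$, and for even $n$ they are different from $1$.

\emph{The case $d\ge2$.} If $W\ne\{0\}$, then by \eqref{eq:rel} the matrix $\cA(t)$ has two eigenvalues with quotient $e^{2\pi i\kappa}\ne1$. So $t$ is a zero of the real-analytic function $\det\bigl(\cA\otimes I-e^{2\pi i\kappa}I\otimes\cA\bigr)$. By \eqref{eq:floquet} this function has no large zeros. Hence it has only finitely many zeros in $[1,\infty)$.

\emph{The case $d=1$, $n$ even.} If $W_b\ne\{0\}$, there is $U\in W_b\setminus\{0\}$ with $AU=\rho_1U$, $BU=\rho_2U$ and $|\rho_1|=|\rho_2|=1$. By \eqref{eq:rel}, the eigenvalues belonging to $U^*$ are $\bar\rho_1$ and $\rho_2$. So either $\rho_1=\pm1$, or $\rho_2$ is a multiple eigenvalue of $B$. By \eqref{eq:modular}, the substitution $U\mapsto U(it\,\cdot)$ carries $W$ to the corresponding space for the parameter $1/t$, and it turns $B$ into $A$. Thus $t$ is a zero of $\det(\cA(t)^2-I)$ or of the discriminant of the characteristic polynomial of $\cA(1/t)$. By \eqref{eq:floquet}, neither of these real-analytic functions vanishes identically. So every compact interval contains only finitely many such $t$.

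It remains to exclude large $t$. Expand $U$ as in the proof of Theorem~\ref{thm:crit}, with $\rho_1=e^{2\pi i\xi}$. By \eqref{eq:floquet} we can choose $\xi$ with $|\xi|\asymp t^{-1/2}$. Since $B$ shifts the sequence $c$ by $\kappa=p$, we have $|c_{\nu+p}|=|c_\nu|$.

Put $b_k=|a_{\xi+k}|$. For large $t$ and $l=\xi+k$ with $k\ne0$, the coefficient in \eqref{eq:rec} with $j=0$ has modulus at least $C^{-1}(\alpha|k|)^n$. For $j\ne0$ we have $|Q(j/\beta-\alpha l/\kappa)|\le C(\alpha|k||j|)^n$. Hence
\begin{equation}\label{eq:bk}
b_k\le C^2\sum_{j\ne0}|j|^ne^{-\pi t|j|}\,b_{k-j}\qquad\text{for }k\ne0.
\end{equation}
Fix $\Lambda>1$ with $C^2\sum_{j\ne0}|j|^n\Lambda^{-|j|}<1$, and let $t$ be so large that $r=\Lambda e^{-\pi t}<1$. The sequence $b_kr^{-|k|}$ tends to zero, so it attains a positive maximum $m$. Inserting $b_{k-j}\le mr^{|k|-|j|}$ into \eqref{eq:bk} gives $b_kr^{-|k|}<m$ for $k\ne0$. Therefore $m=b_0$, and $b_k\le r^{|k|}b_0$ for all $k$. For $k=-p\operatorname{sgn}\xi$ we have $|c_{\xi+k}|=|c_\xi|$, and so
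\[
e^{-\pi tp+2\pi t|\xi|}=\frac{b_k}{b_0}\le\Lambda^pe^{-\pi tp}.
\]
Thus $t|\xi|$ is bounded. For large $t$ this contradicts $|\xi|\asymp t^{-1/2}$.
\end{proof}

\subsection{The set of all counterexamples}

\begin{corollary}
For every $n\ge2$, the counterexamples to the frame set conjecture for $h_n$ form a countably infinite set without accumulation points in the region $\{\alpha,\beta>0:\alpha\beta<1\}$. For $n=2$ and $n=3$, a hyperbola $\alpha\beta=\delta<1$ meets the complement of $\fs(h_n)$ if and only if $\delta=p/q$ in lowest terms with $q-p\le n$.
\end{corollary}

\begin{proof}
The fractions $p/q<1$ with $q-p\le n$ accumulate only at $1$. Now combine Lemma~\ref{lem:W}, Theorems~\ref{thm:exist} and~\ref{thm:finite}, and \cite{LN}.
\end{proof}

For $n\ge4$, the hyperbolas with $4\le q-p\le n$, and for even $n$ also those with $q-p=3$, contain at most finitely many counterexamples each. Whether they contain any remains open.

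\end{document}
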